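\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\II}{I\hspace{-0.1cm}I}
\newcommand{\St}{\tilde\Sigma}
\newcommand{\Bt}{\tilde B}
\newcommand{\Pt}{\tilde P}
\newcommand{\nn}{\mathbf n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\area}{\operatorname{Area}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\title{Hyperbolic manifolds with concave boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a closed surface of genus at least $2$. Given a metric $d$ on $\Sigma$ with curvature at least $-1$ in the sense of Aleksandrov, and a conformal structure $c$, we show that exactly one hyperbolic end has conformal structure $c$ at infinity and contains a convex surface with induced metric $d$. No regularity is assumed. We also show that a hyperbolic end is determined by the induced metrics on any two disjoint convex surfaces in it. Both results come from a minimum principle on Teichm\"uller space.
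\end{abstract}

\tableofcontents

\paragraph{The two sides of a convex surface}

By the work of Aleksandrov and Pogorelov \cite{Al,Po}, closed convex surfaces in $H^3$ are classified by their induced metrics. In higher genus this statement splits into two problems, one for each side of the surface.

On the convex side one looks for a compact hyperbolic 3-manifold with a given boundary metric. For smooth metrics of curvature $K>-1$, existence is due to Labourie \cite{L92a} and uniqueness to Schlenker \cite{S06}. Dular and Schlenker \cite{DS} have recently proved uniqueness for convex cores.

The concave side is a funnel which extends to infinity. Here the boundary metric leaves finitely many free parameters, as many as there are in the conformal structure at infinity. We solve the resulting exterior Weyl problem for arbitrary Aleksandrov metrics. The holonomy of a funnel need not be discrete, and its boundary need not develop injectively. So there is no convex body in $H^3$ to which the method of \cite{S06} could be applied.

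\paragraph{Convex surfaces in hyperbolic ends}

Throughout, $\Sigma$ is a closed oriented surface of genus $g\geq 2$. We write $\cT$ for its Teichm\"uller space, $\cP$ for its space of marked complex projective structures, and $\pi:\cP\to\cT$ for the forgetful map. Each $\sigma\in\cP$ is the structure at infinity of a {\bf hyperbolic end} $E(\sigma)$. This is a hyperbolic manifold homeomorphic to $\Sigma\times(0,\infty)$, whose completion is bounded by a concave pleated surface $\partial_0E(\sigma)$.

A convex surface must be allowed to touch $\partial_0E(\sigma)$, so it is convenient to describe it by its exterior, in the manner of \cite{Sm}.

\begin{df}\label{df:convex}
A {\bf height function} on a hyperbolic manifold $N\simeq\Sigma\times(0,\infty)$ is a proper $C^1$ function $r:N\to(0,\infty)$ which has unit gradient and is convex along geodesics. A {\bf convex surface} in an end $E$ is the metric boundary $S$ of an open neighborhood of infinity $N\subset E$, isotopic to $E$, which carries a height function. Its {\bf induced metric} is the decreasing limit, as $t\to0$, of the path metrics of the level sets $\{r=t\}$. We write $S<S'$ if the exterior of $S'$ is contained in $\{r>\epsilon\}$ for some $\epsilon>0$.
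\end{df}

For a closed locally convex surface in $E$, isotopic to $\Sigma$, the function $r$ is the distance to the surface and the induced metric is the usual path metric. The pleated surface $\partial_0E$ is another example. Metrics are always marked: two of them are identified when they are related by an isometry homotopic to the identity.

\paragraph{Main results}

\begin{thm}\label{tm:main}
The induced metric on a convex surface in a hyperbolic end is a metric on $\Sigma$ with curvature at least $-1$ in the sense of Aleksandrov. Let $d$ be any such metric and let $c\in\cT$. There is exactly one $\sigma\in\cP$ such that $\pi(\sigma)=c$ and $E(\sigma)$ contains a convex surface with induced metric $d$.
\end{thm}

We denote this projective structure by $\sigma(d,c)$. The condition at infinity can be replaced by a second metric.

\begin{thm}\label{tm:two}
Let $d_-,d_+$ be two metrics on $\Sigma$. At most one hyperbolic end contains convex surfaces $S_-<S_+$ with induced metrics $d_-$ and $d_+$.
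\end{thm}

For instance, a quasifuchsian manifold is determined by the metrics on two disjoint convex surfaces lying on the {\em same} side of its convex core. The next statement tells how to recover the end from the two metrics. It uses an identification of $\cP$ with $T^*\cT$, fixed in sections 1 and 2.

\begin{thm}\label{tm:min}
For each $d$, the section $c\mapsto\sigma(d,c)$ is the differential of a $C^1$ function $W_d:\cT\to\R$. If $S_-<S_+$ are convex surfaces in $E(\sigma)$ with induced metrics $d_-$ and $d_+$, then $W_{d_+}-W_{d_-}$ attains its minimum over $\cT$ at $\pi(\sigma)$, and only there.
\end{thm}

For smooth metrics the surface is unique, as well as the end.

\begin{thm}\label{tm:smooth}
Let $h$ be a smooth metric on $\Sigma$ with curvature $K>-1$, and let $c\in\cT$. Up to isometries of $H^3$, there is exactly one smooth equivariant isometric immersion of $(\St,h)$ in $H^3$ whose Gauss map, on the concave side, induces the conformal structure $c$.
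\end{thm}

It follows that when the two surfaces of Theorem \ref{tm:two} are smooth and strictly convex, the compact hyperbolic manifold between them is determined by its boundary metric. For a general $d$ we prove that the end is unique, but not that the position of the surface in it is unique.

\paragraph{Known cases}

When $d$ is hyperbolic the surface is $\partial_0E$, and Theorem \ref{tm:main} is the theorem of Dumas and Wolf \cite{DW} on grafting a fixed hyperbolic surface. We use their theorem in the proof.

Spaces of smooth equivariant isometric immersions were studied by Labourie \cite{L92b}. For metrics of constant curvature, existence in Theorem \ref{tm:smooth} is the surjectivity of smooth grafting, see \cite{BMS}. The closest earlier work is Schlenker's recent preprint \cite{S26}, which treats the smooth problem, for the induced metric and for the third fundamental form. We claim no priority for Theorem \ref{tm:smooth} where it overlaps with \cite{S26}. We give an independent proof, because the inequality behind it is what leads to Theorems \ref{tm:main}--\ref{tm:min}.

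For general Aleksandrov metrics, Slutskiy \cite{Sl} proved existence on the convex side in quasifuchsian manifolds, and Prosanov \cite{Pr} proved rigidity in the Fuchsian case. Questions of the same kind for ideal polyhedral surfaces are considered in \cite{SY,LL}. Those surfaces are not compact and are not covered here.

\paragraph{Outline of the proofs}

Let a smooth convex surface move outwards in a fixed end, with speed $\psi$ and shape operator $B$. Suppose that the same path of metrics is realized with another conformal structure at infinity, with shape operator $B'$. The first realization gains action at the rate $2\int\psi\det B$, and the second at the rate $\int\psi\det B\,\tr(B'^{-1}B)$. The Gauss equation gives $\det B'=\det B$, so the second rate is larger. We use this comparison twice.

Near a given conformal structure, it says that the Hessian of the action increases as the surface moves outwards. Every smooth convex surface lies between two negatively curved ones, and for those infinitesimal rigidity follows from an integration by parts. The Hessian is thus trapped, and cannot blow up. This proves infinitesimal rigidity in general (section 3), and Theorem \ref{tm:smooth} follows by a covering argument (section 4).

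The comparison then holds on all of $\cT$, and it survives the passage to non-smooth limits. In section 5 we show that the limit $W_d$ of the actions depends only on the limit metric $d$. The reason is that mean curvature cannot concentrate at a point. If $S\subset E(\sigma)$ has induced metric $d$, then $W_d$ is squeezed at $\pi(\sigma)$ between the action of $\partial_0E(\sigma)$ and that of a smooth surface beyond $S$. Both have differential $\sigma$ there. So $\sigma$ is the differential of a function which depends only on $d$ (section 6).

Several of these ideas have a history. The action is a form of the renormalized dual volume of Krasnov and Schlenker \cite{KS}, and its variation is the Schl\"afli formula of \cite{RS}. The inequality between $B$ and $B'$ is the one in Herglotz's proof of the rigidity of ovaloids \cite{He}. The trapping argument is a Sturm comparison for Lagrangian subspaces \cite{Ar}. Theorem \ref{tm:two} is a Riemannian version of the sandwich problem of \cite{BSW}. Estimates on the dual volume which are uniform along smooth approximations are also central in \cite{DS}, and the flow in section 5 plays the role of the Ricci flow in \cite{Ri}.

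\section{Background on hyperbolic ends}

\paragraph{The end of a projective structure}

The universal cover of $E(\sigma)$ is obtained by gluing the open half-spaces of $H^3$ bounded by the round disks of $(\St,\sigma)$. Let $m(\sigma)\in\cT$ be the hyperbolic metric of $\partial_0E(\sigma)$. For a metric $h$ and a free homotopy class $\gamma$, let $\ell_h(\gamma)$ be the least length of a curve in $\gamma$. We use the following facts; general references are \cite{KP,Du,Sm}.

\begin{itemize}
\item[(E1)] The distance $r_0$ to $\partial_0E(\sigma)$ is a height function, and the corresponding induced metric is $m(\sigma)$. A curve of class $\gamma$ in $\{r_0\geq\rho\}$ has length at least $\cosh(\rho)\,\ell_{m(\sigma)}(\gamma)$.
\item[(E2)] The map $(m,\pi):\cP\to\cT\times\cT$ is a homeomorphism. Indeed it is continuous by Thurston's grafting theorem and bijective by \cite{DW}, so invariance of domain applies.
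\item[(E3)] If $N$ carries a height function $r$, its universal cover is the union of the half-spaces tangent to the level sets. So $N$ has a projective structure $\sigma$ at infinity, and embeds in $E(\sigma)$ as a neighborhood of infinity. As for the distance to a convex subset of $H^3$, we have $\hess(\sinh r)\geq\sinh(r)\,g_E$ in the barrier sense, where $g_E$ is the hyperbolic metric.
\item[(E4)] Every end is foliated by smooth, strictly convex surfaces of constant curvature $K\in(-1,0)$, which tend to $\partial_0E$ as $K\to-1$ \cite{L91}.
\end{itemize}

\paragraph{Smooth convex surfaces}

From now on, ``smooth convex'' means $C^\infty$ with positive definite second fundamental form. Let $\cH$ be the space of smooth metrics on $\Sigma$ with $K>-1$. For $h\in\cH$, let $\cE_h$ be the set of smooth, positive, $h$-self-adjoint fields $B:T\Sigma\to T\Sigma$ such that
$$ d^\nabla B=0,\qquad \det B=K+1 . $$
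These are the shape operators of the equivariant isometric immersions of $(\St,h)$, with $BY=\nabla_Y\nn$ for the unit normal $\nn$ on the concave side. We write $\II=h(B\cdot,\cdot)$, $H=\tr B$, $JY=\nn\times Y$, and $\Bt=H-B$. Then $B\Bt=\det B$ and $JB=\Bt J$, and $\Bt$ is divergence free by the Codazzi equation.

The surface at signed distance $t$ has metric and principal curvatures
\begin{equation}\label{eq:equi}
h^t=h\big((\cosh t+\sinh t\,B)\cdot,(\cosh t+\sinh t\,B)\cdot\big),\qquad
k_i^t=\frac{k_i+\tanh t}{1+k_i\tanh t}.
\end{equation}
It is smooth convex for $t>-\epsilon$, if $\epsilon>0$ is small. By (E3), $(h,B)$ therefore defines a projective structure $\sigma_{h,B}$ and a smooth convex surface in $E(\sigma_{h,B})$. By (\ref{eq:equi}), negative curvature is inherited by the equidistant surfaces, and $k_i^t<\coth t$ for $t>0$. Also $k_i^t>\tanh t$, which means that
\begin{equation}\label{eq:sinh}
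\hess(\sinh t)-\sinh(t)\,g_E\geq0,\quad\mbox{with kernel }\R\,\partial_t .
\end{equation}

The Gauss map sends $x$ to the endpoint $z$ of the normal ray at $x$. It pulls back the visual metric of $x$ at $z$ to
$$ I^*=h\big((1+B)\cdot,(1+B)\cdot\big). $$
The conformal class of $I^*$ is $\pi(\sigma_{h,B})$, and its curvature is $(\det B-1)/\det(1+B)>-1$.

\paragraph{Approximation}

Convergence of marked metrics means Gromov--Hausdorff convergence of the universal covers, with approximations which commute with the action of $\pi_1\Sigma$. It implies convergence of the diameter and of each $\ell(\gamma)$. Every metric on $\Sigma$ with curvature at least $-1$ is a limit of metrics in $\cH$ (see \cite{Sl,Ri}; a small dilation makes the bound strict).

\begin{lemma}\label{lm:approx}
Let $S$ be a convex surface with height function $r$ and induced metric $d$. There are smooth convex surfaces $S_j>S$ with $\max_{S_j}r\to0$ whose induced metrics converge to $d$.
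\end{lemma}

\begin{proof}
By (E3), $\sinh r$ is uniformly convex near each level set $\{r=t\}$. Smoothing by convolution \cite{GW} approximates it there, in the $C^1$ topology, by smooth functions with positive definite Hessian. So $\{r=t\}$ is a $C^1$ limit of smooth convex surfaces. Let $t\to0$ and take a diagonal sequence.
\end{proof}

\paragraph{First-order deformations}

A Killing field of $H^3$ is described at a point by its value $\tau$ and its rotation vector $\varrho$. The flat connection on the bundle of Killing fields is
$D_Y(\tau,\varrho)=(\nabla_Y\tau+Y\times\varrho,\ \nabla_Y\varrho-Y\times\tau)$,
see \cite[section 4]{S06}. Along a smooth convex surface write $\tau=a+f\nn$ and $\varrho=b+s\nn$, with $a,b$ tangent. The tangent part of the translation component of $D(\tau,\varrho)$ is the endomorphism
\begin{equation}\label{eq:tan}
\nabla a+fB-sJ ,
\end{equation}
where $\nabla$ is now the connection of $h$. The normal parts of both components vanish if and only if
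\begin{equation}\label{eq:nor}
\nabla f=Ba+Jb,\qquad \nabla s=Bb-Ja .
\end{equation}

Holonomy identifies $T_\sigma\cP$ with the first cohomology of $\Sigma$ with coefficients in this flat bundle. The kernel of $d\pi$ consists of the classes of the forms
$$ \omega_q=(\zeta-z)^2\partial_\zeta\otimes q(z)\,dz , $$
where $q$ is a holomorphic quadratic differential and $z,\zeta$ are projective coordinates. The wedge product and the complex Killing form give Goldman's symplectic form on $\cP$.

If a Bers section is taken as zero section, the Schwarzian derivative identifies $\cP$ with $T^*\cT$, and Goldman's form becomes a constant multiple of the canonical one \cite{Ka,Lo}. So we may identify $\cP$ with the real cotangent bundle of $\cT$ in such a way that the Liouville form $\theta$ is a primitive of any given non-zero real multiple of the imaginary part of Goldman's form. The multiple is chosen in Lemma \ref{lm:closed}.

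\section{Equivariant isometric immersions}

\paragraph{The flat connection in a moving frame}

Let $(e^1,e^2)$ be an oriented orthonormal coframe of $h$, and put $e=(e^1,e^2,0)$. Identify $\mathfrak{sl}_2(\C)$ with $\R^3\otimes\C$. The flat connection of the immersion is then $A+ie$, where $A^3$ is the connection form of $h$ and $(A^1,A^2)$ are, up to a common sign, the components of $JB$. In particular, a variation $\dot B$ with $h$ fixed is represented in $T\cP$ by the form $\omega=(0,\pm J\dot B)$, whose values are rotations about tangent lines.

\begin{lemma}\label{lm:manifold}
$\cE_h$ is a manifold of dimension $6g-6$, if it is not empty. For a smooth family $(h_t)$, the union of the $\cE_{h_t}$ is a manifold on which $t$ is a submersion. The map $B\mapsto\sigma_{h,B}$ is an immersion of $\cE_h$ in $\cP$, and the image $L(h,B)$ of its differential depends continuously on $(h,B)$.
\end{lemma}

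\begin{proof}
A real-linear Cauchy--Riemann operator on a line bundle of degree $k$ over $\Sigma$ has index $2k+2-2g$. It is injective if $k<0$ and surjective if $k>2g-2$ \cite[Theorem C.1.10]{MS}. We use the complex structure of $\II$.

The linearized Gauss equation says that $h(\dot B\cdot,\cdot)$ is traceless for $\II$, so that it is the real part of a quadratic differential. On such forms $d^\nabla$ differs from $\bar\partial$ by a term of order $0$. Since $k=4g-4$, it is onto, with kernel of dimension $6g-6$. The implicit function theorem in H\"older spaces and elliptic regularity give the first two claims, and the continuity of the kernel.

Suppose that $\omega=D(\tau,\varrho)$. By (\ref{eq:tan}), $\nabla a+fB-sJ=0$. So the symmetrized derivative of the 1-form $h(a,\cdot)$ is proportional to $\II$. Up to a term of order $0$ this is the conformal Killing equation of $\II$, a Cauchy--Riemann equation with $k=2-2g$. Hence $a=0$, and then $f=s=0$. By (\ref{eq:nor}) $b=0$, so $\dot B=0$.
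\end{proof}

\paragraph{The action}

On any smooth family of pairs $(h,B)$, define a 1-form by
$$ \beta_{h,B}(\dot h)=\frac12\int_\Sigma\tr(\Bt\,h^{-1}\dot h)\,da_h . $$

\begin{lemma}\label{lm:closed}
The identification $\cP\simeq T^*\cT$ can be normalized so that $\sigma^*\theta+\beta$ is closed on every such family.
\end{lemma}

\begin{proof}
Identify the frame bundles of the metrics of the family, smoothly in the parameters. Up to a constant, the imaginary part of Goldman's form on two variations $\delta_1,\delta_2$ is
$$ \int_\Sigma\sum_{k=1,2}\delta_1A^k\wedge\delta_2e^k-\delta_2A^k\wedge\delta_1e^k . $$
This is the exterior derivative of the 1-form $\delta\mapsto\int A^1\wedge\delta e^1+A^2\wedge\delta e^2$. Write $\delta e=Me$, so that the symmetric part of $M$ is $\frac12h^{-1}\delta h$. In a principal frame the last integrand is $\pm(k_1M_{22}+k_2M_{11})\,da_h=\pm\tr(\Bt M)\,da_h$. So that 1-form is $\pm\beta$.
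\end{proof}

Let $(h_t)_{t\in[0,1]}$ be a smooth path in $\cH$, and let $U\subset\cT$ be open and contractible. A {\bf lift} of $(h_t)$ over $U$ is a smooth family $B_{t,c}\in\cE_{h_t}$, $c\in U$, with $\pi(\sigma_{h_t,B_{t,c}})=c$. For a lift, $\sigma^*\theta+\beta$ has a primitive $(t,c)\mapsto W_t(c)$. The form $\sigma^*\theta$ vanishes on $\partial_t$, and $\beta$ vanishes in the directions of $U$. Therefore $dW_t(c)=\sigma_{h_t,B_{t,c}}$, and for $c,c_0\in U$,
\begin{equation}\label{eq:stokes}
(W_1-W_0)(c)-(W_1-W_0)(c_0)=\int_0^1\Big(\beta_{h_t,B_{t,c}}(\dot h_t)-\beta_{h_t,B_{t,c_0}}(\dot h_t)\Big)\,dt .
\end{equation}

\paragraph{The comparison lemma}

A smooth family $(S_t)$ of smooth convex surfaces in a fixed end is {\bf increasing} if its normal speed $\psi_t$ is positive. We parametrize it along the normals, so that its data $(h_t,B_t)$ satisfy $\dot h_t=2\psi_t\,h_t(B_t\cdot,\cdot)$.

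\begin{lemma}\label{lm:compare}
Let $(S_t)$ be an increasing family in $E(\sigma)$, and let $c_0=\pi(\sigma)$. Let $(B_{t,c})$ be a lift of $(h_t)$ over $U\ni c_0$ with $B_{t,c_0}=B_t$. For $t<t'$, the function $W_{t'}-W_t$ attains its minimum over $U$ at $c_0$, and only there.
\end{lemma}

\begin{proof}
By the Gauss equation $\det B_{t,c}=\det B_t$. So the integrand in (\ref{eq:stokes}) is
$$ \int_\Sigma\psi_t\det(B_t)\big(\tr(B_{t,c}^{-1}B_t)-2\big)\,da_{h_t}. $$
The endomorphism $B_{t,c}^{-1}B_t$ is diagonalizable, with positive eigenvalues of product $1$. Its trace is at least $2$, with equality only where $B_{t,c}=B_t$. If $c\neq c_0$, equality cannot hold on all of $\Sigma$.
\end{proof}

\section{Infinitesimal rigidity}

A smooth convex surface, with data $(h,B)$, is called {\bf rigid} if $L(h,B)$ is transverse to the fiber of $\pi$. Equivalently, $B\mapsto\pi(\sigma_{h,B})$ is a local diffeomorphism from $\cE_h$ to $\cT$ at $B$.

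\begin{lemma}\label{lm:rigid}
Every smooth convex surface in a hyperbolic end is rigid.
\end{lemma}

We first treat a special case, and then build the families which reduce the general case to it.

\paragraph{Negative curvature}

\begin{lemma}\label{lm:negative}
A smooth convex surface with $K<0$ is rigid.
\end{lemma}

\begin{proof}
Let $\omega=(0,\pm J\dot B)$ represent a vector of $L(h,B)\cap\ker d\pi$. Then $\omega+\omega_q=D(\tau,\varrho)$ for some $q$ and some section $(\tau,\varrho)$, where $\omega_q$ is pulled back by the Gauss map.

The values of $\omega_q$ at $x$ are parabolic fields which fix the endpoint of the normal ray. Their translation and rotation vectors are tangent to the surface, so (\ref{eq:nor}) holds. In the upper half-space, place $x$ at height $1$ above that endpoint $z=0$. The field $w\zeta^2\partial_\zeta$ has the horizontal value $-\bar w$ at $x$, and the differential of the Gauss map is $P/2$, where $P=1+B$. Hence (\ref{eq:tan}) gives
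$$ \nabla a+fB-sJ=QP , $$
with $Q$ antilinear, that is, $\tr Q=\tr(JQ)=0$. Multiply on the right by $\Pt=1+\Bt$, which is divergence free and satisfies $P\Pt=\det P$. The two traces give
$$ \dv(\Pt a)=-f\tr(B\Pt),\qquad \dv(\Pt Ja)=-s\tr\Pt . $$
Integrate these equations against $f$ and $s$, and use $\Pt J=JP$:
\begin{equation}\label{eq:ibp}
\int_\Sigma f^2\tr(B\Pt)+s^2\tr\Pt=\int_\Sigma\langle\nabla f,\Pt a\rangle-\langle J\nabla s,Pa\rangle .
\end{equation}
Eliminating $b$ from (\ref{eq:nor}) gives $J\nabla s=\Bt\nabla f-Ka$. Since $\Pt-\Bt P=-K$, the right-hand side of (\ref{eq:ibp}) is $\int K\langle Pa,a\rangle-K\langle\nabla f,a\rangle$. Since $\int\langle\nabla f,J\nabla s\rangle=0$, we also have $\int K\langle\nabla f,a\rangle=\int\langle\Bt\nabla f,\nabla f\rangle$. Altogether,
$$ \int_\Sigma\langle\Bt\nabla f,\nabla f\rangle+f^2\tr(B\Pt)+s^2\tr\Pt-K\langle Pa,a\rangle=0 . $$
Each term is non-negative, so $f=s=0$ and $a=0$, and then $b=0$. It follows that $Q=0$, so $q=0$ and $\omega=0$.
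\end{proof}

\paragraph{Increasing families}

Fix a smooth convex surface $S_0$ and a number $R>0$. Let $r$ be the distance to $S_0$ on its closed exterior. A smooth function $F$ on this exterior is {\bf admissible} if
$$ \hess F>F\,g_E,\qquad F<0\mbox{ on }S_0,\qquad F>0\mbox{ on }\{r\geq R\}. $$
Admissible functions form a convex set. Put $F_0=\sinh r$ and $F_2=\sinh r-\sinh R$, and for $F$ admissible set
$$ G_t=(1-t)F_0+tF\quad(0\leq t\leq1),\qquad G_t=(2-t)F+(t-1)F_2\quad(1\leq t\leq2). $$
Let $S_t(F)$ be the zero set of $G_t$.

\begin{lemma}\label{lm:family}
\begin{enumerate}
\item The $S_t(F)$ are smooth convex surfaces which depend continuously on $(t,F)$. They form increasing families on $[0,1]$ and on $[1,2]$, going from $S_0$ to $\{F=0\}$ and then to $\{r=R\}$.
\item Every smooth convex surface $S\subset\{0<r<R\}$ is the zero set of an admissible function.
\end{enumerate}
\end{lemma}

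\begin{proof}
Let $t>0$. By (\ref{eq:sinh}) we have $\hess G_t>G_t\,g_E$, and $G_t<0$ on $S_0$. Along a ray normal to $S_0$, the function $G_t'\sinh r-G_t\cosh r$ is positive at $r=0$, and its derivative $(G_t''-G_t)\sinh r$ is non-negative. So $G_t/\sinh r$ has positive derivative, and $G_t$ has exactly one zero on the ray. This zero is simple and lies in $(0,R]$. Thus $S_t(F)$ is a smooth graph over $S_0$, with second fundamental form $\hess G_t/|\nabla G_t|>0$. The family is smooth at $t=0$ as well, since $F_0$ vanishes simply on $S_0$.

On $S_t(F)$ we have $F\leq0\leq F_0$ if $t\leq1$, and $F_2\leq0\leq F$ if $t\geq1$. In each case one of the two inequalities is strict. So $\partial_tG_t<0$ there, and the normal speed is positive.

For the second point let $y=\sinh\delta$, where $\delta$ is the signed distance to $S$. Choose $\epsilon>0$ such that $y$ is smooth and satisfies (\ref{eq:sinh}) where $y>-2\epsilon$. Let $\chi$ be a smooth function, constant on $(-\infty,-\epsilon]$, with $\chi''>0$ on $(-\epsilon,\infty)$ and $\chi(0)=0$. Let $F=\chi(y)$, extended inwards by its constant negative value. Then
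$$ \hess F-F\,g_E=\chi'(y)(\hess y-y\,g_E)+\chi''(y)\,dy^2+\big(y\chi'(y)-\chi(y)\big)g_E . $$
The three terms are non-negative. The last is positive definite off $S$, and the sum of the first two is positive definite on $S$.
\end{proof}

\paragraph{Proof of Lemma \ref{lm:rigid}}

Let $S\subset E(\sigma)$ be smooth convex. By (E4) there is a smooth conve surface $S_0<S$ of negative curvature. Choose $R$ with $S\subset\{r<R\}$. Call an admissible $F$ {\em good} if all the surfaces $S_t(F)$, $0\leq t\leq2$, are rigid. The function $\sinh r-\frac12\sinh R$ is good by Lemma \ref{lm:negative}, since its surfaces are equidistant from $S_0$. Goodness is an open condition. We show that it is also closed.

All the subspaces $L(S_t(F))$ lie in the same space $T_\sigma\cP$. Fix coordinates on $\cT$ near $c_0=\pi(\sigma)$, and the associated coordinates on $T^*\cT$. Let $F$ be good. By Lemma \ref{lm:manifold} and the inverse function theorem, each of its two increasing families has a lift over a small ball around $c_0$, passing through the given surfaces. Then $L(S_t(F))$ is the graph of the Hessian matrix $M_t$ of $W_t$ at $c_0$. Lemma \ref{lm:compare} gives
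$$ M_0\leq M_t\leq M_2 . $$
The two bounds are determined by $S_0$ and by $\{r=R\}$, so they do not depend on $F$. The graphs of the symmetric matrices between $M_0$ and $M_2$ form a compact set of subspaces, all transverse to the fiber. By the continuity of $L$, a limit of good functions is good.

The set of admissible functions is convex, so all of them are good. By Lemma \ref{lm:family}, $S=S_1(F)$ for one of them. \qed

\section{Compactness}

A subset of $\cH$ is {\bf bounded} if the diameter is bounded on it, and so is $\ell_h(\gamma)$ for each $\gamma$. The area is then bounded above, and it is at least $4\pi(g-1)$ by the Gauss--Bonnet formula. Convergent sequences are bounded. The letter $C$ denotes constants which depend only on the bounded subset of $\cH$ and the compact subset of $\cT$ under consideration.

\begin{lemma}\label{lm:bounds}
Let $h$ range in a bounded set, and let $B\in\cE_h$ be such that $c=\pi(\sigma_{h,B})$ ranges in a compact set. Then $\sigma=\sigma_{h,B}$ stays in a compact subset of $\cP$. If $m_c$ is the hyperbolic metric conformal to $I^*$, then
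$$ m_c\leq I^*\leq C\,m_c,\qquad \int_\Sigma H\,da_h\leq C . $$
\end{lemma}

\begin{proof}
By (E1), $\ell_{m(\sigma)}\leq\ell_h$, so $m(\sigma)$ stays in a compact subset of $\cT$. By (E2), $\sigma$ stays in a compact set. Using (E1) again, the minimum of $r_0$ on the surface $S$ is bounded. So is the diameter of $S$, and hence $S\subset\{r_0\leq R\}$ for a uniform $R$.

By compactness, each point $z$ of $(\St,\sigma)$ lies in a round disk whose Poincar\'e metric at $z$ is at most $Cm_c$. Consider the horoball centered at $z$ which lies at depth $R$ in the corresponding half-space. Its interior is disjoint from the lift of $S$. So the normal ray ending at $z$ starts outside this horoball, and $I^*\leq e^{2R}Cm_c$ at $z$.

The curvature of $I^*$ is larger than $-1$, so $I^*\geq m_c$ by the maximum principle. Finally the area form of $I^*$ is $(1+H+\det B)\,da_h$.
\end{proof}

\paragraph{Proof of Theorem \ref{tm:smooth}}

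We use Labourie's compactness theorem \cite[Th\'eor\`eme D]{L89}. It concerns a sequence of convex immersions of a surface in $H^3$, normalized at a base point, whose induced metrics converge smoothly to a metric with $K>-1$. If the integrals of the mean curvatures over compact sets are bounded, then a subsequence converges smoothly.

Let $(h_t)_{t\in[0,1]}$ be a smooth path in $\cH$, and consider the map
$$ \{(t,B)~:~B\in\cE_{h_t}\}\longrightarrow[0,1]\times\cT,\qquad(t,B)\longmapsto(t,\pi(\sigma_{h_t,B})). $$
It is a local diffeomorphism by Lemmas \ref{lm:manifold} and \ref{lm:rigid}. It is proper by Lemma \ref{lm:bounds} and Labourie's theorem. So it is a trivial covering with finitely many sheets, and the number of components of $\cE_{h_t}$ does not depend on $t$.

Any two metrics in $\cH$ are joined by such a path: multiply both by a large constant and interpolate linearly. Suppose that $h$ has constant curvature in $(-1,0)$. The existence and uniqueness of minimal Lagrangian maps between hyperbolic surfaces \cite{L92b} says that the conformal class of $h(B\cdot,B\cdot)$ defines a bijection $\cE_h\to\cT$. It is continuous, so $\cE_h$ is connected by invariance of domain. The covering therefore has one sheet. \qed

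\medskip

For $h\in\cH$ we may now write $\sigma(h,c)$ for the projective structure of the smooth solution. Every path in $\cH$ has a unique lift over $\cT$. Fix $c_*\in\cT$, and let $W_h$ be the primitive of $\sigma(h,\cdot)$ which vanishes at $c_*$. It depends only on the isotopy class of $h$.

\begin{cor}\label{cr:min}
Let $S<S'$ be smooth convex surfaces in $E(\sigma)$, with induced metrics $h$ and $h'$. Then $W_{h'}-W_h$ attains its minimum over $\cT$ at $\pi(\sigma)$, and only there.
\end{cor}

\begin{proof}
Lemma \ref{lm:family}, with $S_0=S$, gives an increasing family from $S$ to $S'$. Apply Lemma \ref{lm:compare} with $U=\cT$.
\end{proof}

\paragraph{Mean curvature of small balls}

\begin{lemma}\label{lm:balls}
Under the hypotheses of Lemma \ref{lm:bounds}, the integral of $H$ over any $h$-ball of radius $\rho$ is at most $C\sqrt\rho$.
\end{lemma}

\begin{proof}
Since $\ell_h\geq\ell_{m(\sigma)}$, there is a uniform $\rho_1>0$ such that the balls of radius $\rho_1$ in $(\St,h)$ embed in $\Sigma$. It is enough to consider $\rho\leq\rho_1$. Let $M(\rho)$ be the integral of $H$ over the ball of radius $\rho$ around $x\in\St$.

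Consider the immersion as a map $X:\St\to H^3\subset\R^{3,1}$, and let $f=-\langle X,X(x)\rangle\geq1$. Then $\hess f=fh+\langle\nn,X(x)\rangle\II$, so that
$$ \dv(\Bt\nabla f)=fH+2\langle\nn,X(x)\rangle\det B . $$
On the ball of radius $\rho$, both $|\nabla f|$ and $|\langle\nn,X(x)\rangle|$ are at most $\sinh\rho$. Moreover $0\leq\Bt\leq H$ and $\int_\Sigma\det B\leq\area(h)$. By the coarea formula $M$ is absolutely continuous, and the divergence theorem gives, for almost all $\rho$,
$$ M(\rho)\leq\sinh(\rho)\,\big(M'(\rho)+C\big). $$
Equivalently, the derivative of $M(\rho)\coth(\rho/2)$ is at least $-C\coth(\rho/2)$. Integrating from $\rho$ to $\rho_1$ and using Lemma \ref{lm:bounds}, we get $M(\rho)\leq C\rho\,(1+|\log\rho|)$.
\end{proof}

\section{Spaces of metrics}

The aim of this section is to extend $h\mapsto W_h$ to Aleksandrov metrics.

\paragraph{Conformal factors}

Write $h\in\cH$ as $e^{2u}m$, with $m$ hyperbolic, and let $\Delta$ be the Laplacian of $m$. Then
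\begin{equation}\label{eq:w}
w:=e^{2u}-1-\Delta u=(K+1)e^{2u}>0 ,
\end{equation}
so $u>0$ by the maximum principle.

We use two results of Reshetnyak \cite[\S7]{Re} on metrics $e^{2u}|dz|^2$ for which $\Delta u$ is a measure. First, an isometry between two such metrics is conformal and identifies the conformal factors. Second, suppose that $u_j\to u$ in $L^1$ and $-\Delta u_j=\nu_j^+-\nu_j^-$, where the $\nu_j^\pm$ are weakly convergent positive measures. If the limit of $\nu_j^+$ has no atom of mass $2\pi$ or more, then the distance functions converge uniformly.

\begin{lemma}\label{lm:conformal}
Let $h=e^{2u}m$ range in a bounded subset of $\cH$.
\begin{enumerate}
\item The class of $m$ stays in a compact subset of $\cT$, and $d_h\leq C\,d_m^{\,\alpha}$ for a uniform $\alpha\in(0,1)$.
\item Any sequence has a subsequence such that, after isotopies, $m_j\to m$ smoothly, $u_j\to u$ in $L^1$, and $d_{h_j}$ converges uniformly to the distance of $e^{2u}m$. The pair $(m,u)$ is determined, up to isotopy, by the marked limit.
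\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from $m\leq h$. Let $A(r)$ and $\Lambda(r)$ be the area and perimeter, for $h$, of a small $m$-disk of radius $r$. Its complement has $h$-area bounded below, again because $m\leq h$. The bounds on the curvature, diameter and area of $h$ give a uniform isoperimetric inequality \cite{Cr}, so $A\leq C\Lambda^2$. By the Cauchy--Schwarz inequality, $\Lambda^2\leq2\pi\sinh(r)A'$. Hence $A(r)\leq Cr^{2\alpha}$ for a uniform $\alpha$. Now $A(r)$ is the Dirichlet energy of any function $d_h(x,\cdot)$ on the disk, so Morrey's lemma gives the H\"older bound.

By (\ref{eq:w}), $u_j$ and $\Delta u_j$ are bounded in $L^1$. So we can arrange that $m_j\to m$, that $u_j\to u$ in $L^1$, and that the measures $\nu_j^+=(K_j+1)\,da_{h_j}$ and $\nu_j^-=da_{h_j}$ converge weakly. The limit of $\nu_j^-$ has bounded logarithmic potential, by the estimate on $A(r)$. If the limit of $\nu_j^+$ had an atom of mass at least $2\pi$ at $z=0$, we would have $e^{2u}\geq|z|^{-2}/C$ near it. This is impossible, since $e^{2u}$ is integrable by Fatou's lemma. The second point now follows from Reshetnyak's two theorems.
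\end{proof}

\paragraph{Continuity of the action}

\begin{lemma}\label{lm:continuity}
Let $d$ be a metric on $\Sigma$ with curvature at least $-1$. There is a function $W_d:\cT\to\R$ such that $W_{h_j}\to W_d$ pointwise for every sequence $h_j\in\cH$ converging to $d$.
\end{lemma}

\begin{proof}
Fix $c\in\cT$. By Lemma \ref{lm:bounds}, $W_h(c)$ is bounded on bounded sets. By Lemma \ref{lm:conformal} it is therefore enough to consider two bounded sequences $h_j=e^{2u_j}m_j$ and $h'_j=e^{2u'_j}m'_j$ with the same limits $m$ and $u$, and to show that $W_{h_j}(c)-W_{h'_j}(c)\to0$. We join $h_j$ to $h'_j$ by a path in $\cH$ and apply (\ref{eq:stokes}) with $c_0=c_*$.

{\em Smoothing.} Starting from $u_j$, solve
\begin{equation}\label{eq:flow}
\partial_tv=\Delta v+1-e^{2v},
\end{equation}
where $\Delta$ is the Laplacian of $m_j$. By the maximum principle, the solution $v_j(t)$ is smooth and non-negative for all $t\geq0$. The function $w=-\partial_tv_j$ is the quantity (\ref{eq:w}) for the metric $h_j(t)=e^{2v_j(t)}m_j$. It satisfies $\partial_tw=\Delta w-2e^{2v_j}w$, so
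\begin{equation}\label{eq:heat}
0<w(t)\leq e^{t\Delta}w(0),\qquad \|w(0)\|_{L^1}\leq C .
\end{equation}
Thus $h_j(t)\in\cH$ and $h_j(t)\leq h_j$. In particular, all these metrics lie in one bounded set.

{\em The smoothing changes the action very little.} Let $\mu_t=H\,da$ be the mean curvature measure of the smooth solution with metric $h_j(t)$ and conformal structure $c$, or $c_*$. By Lemmas \ref{lm:balls} and \ref{lm:conformal}, $\mu_t$ gives mass at most $Cr^{\alpha/2}$ to the $m_j$-disks of radius $r$. Let $p_t$ be the heat kernel of $m_j$. Its Gaussian upper bound gives $\int p_t(x,y)\,d\mu_t(y)\leq Ct^{\alpha/4-1}$ for $t\leq1$. Since $\dot h_j=-2wh_j$, (\ref{eq:heat}) yields
$$ |\beta(\dot h_j)|=\int_\Sigma w(t)\,d\mu_t\leq Ct^{\alpha/4-1}. $$
So for $\epsilon\in(0,1)$,
\begin{equation}\label{eq:small}
|W_{h_j(\epsilon)}(c)-W_{h_j}(c)|\leq C\epsilon^{\alpha/4},
\end{equation}
and the same holds for $h'_j$.

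{\em The smoothed metrics have the same limit.} We have $0\leq v_j(t)\leq e^{t\Delta}u_j\leq C/t$ for $t\leq1$. By parabolic regularity the $v_j$ are precompact in $C^\infty$ for positive times. By (\ref{eq:heat}), $\|v_j(t)-u_j\|_{L^1}\leq Ct$. So any limit solves (\ref{eq:flow}) for the metric $m$, and tends to $u$ in $L^1$ as $t\to0$. There is only one such solution, because the $L^1$ distance between two solutions of (\ref{eq:flow}) does not increase. Hence $h_j(\epsilon)$ and $h'_j(\epsilon)$ converge smoothly to the same metric, which has $K\geq-1$.

Let $\delta\in(0,1)$. Dilating either metric by $e^{2\delta}$ changes $W(c)$ by at most $C\delta$, since $\int H\leq C$ along the dilation. The common limit of the dilated metrics has $K>-1$. So for large $j$ the segment between them lies in $\cH$, and the integral of $\beta$ along it tends to $0$. Together with (\ref{eq:small}) this gives
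$$ \limsup_{j\to\infty}|W_{h_j}(c)-W_{h'_j}(c)|\leq C(\epsilon^{\alpha/4}+\delta), $$
where $\epsilon$ and $\delta$ are arbitrary.
\end{proof}

\begin{lemma}\label{lm:hyp}
If $m$ is a hyperbolic metric, then $W_m$ is $C^1$, and $dW_m(c)$ is the unique $\sigma$ with $m(\sigma)=m$ and $\pi(\sigma)=c$.
\end{lemma}

\begin{proof}
Let $h_j\to m$. The sections $dW_{h_j}=\sigma(h_j,\cdot)$ are locally bounded by Lemma \ref{lm:bounds}. By (E1), any limit point $\sigma$ of $\sigma(h_j,c)$ satisfies $\ell_{m(\sigma)}\leq\ell_m$. For two hyperbolic metrics this forces $m(\sigma)=m$ \cite[Theorem 3.1]{Th}. By (E2), $dW_{h_j}$ therefore converges pointwise to the stated section, which is continuous. Integrate along paths and use dominated convergence.
\end{proof}

\section{Proof of the main theorems}

By Lemmas \ref{lm:approx} and \ref{lm:conformal}, the induced metric of a convex surface is a metric on $\Sigma$ which is a uniform limit of metrics with $K>-1$. So its curvature is at least $-1$. This is the first assertion of Theorem \ref{tm:main}.

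\paragraph{Uniqueness in Theorem \ref{tm:main}}

Let $S\subset E(\sigma)$ be a convex surface with induced metric $d$, and let $c_0=\pi(\sigma)$ and $m=m(\sigma)$. Approximate $S$ by smooth convex surfaces $S_j$ as in Lemma \ref{lm:approx}. In the same way, approximate $\partial_0E(\sigma)$ by smooth convex surfaces $S_j^-<S_j$. Choose one smooth convex surface $S^+$ beyond all the $S_j$, and call $h^+$ its induced metric.

Apply Corollary \ref{cr:min} to $S_j^-<S_j$ and to $S_j<S^+$, and pass to the limit with Lemma \ref{lm:continuity}. For all $c\in\cT$ we obtain
$$ W_m(c)-W_m(c_0)\ \leq\ W_d(c)-W_d(c_0)\ \leq\ W_{h^+}(c)-W_{h^+}(c_0). $$
The differential of the left-hand side at $c_0$ is $\sigma$, by Lemma \ref{lm:hyp}. The differential of the right-hand side is $\sigma(h^+,c_0)=\sigma$. So $W_d$ is differentiable at $c_0$, and
\begin{equation}\label{eq:dW}
\sigma=dW_d(c_0).
\end{equation}
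The right-hand side depends only on $d$ and $c_0$. \qed

\paragraph{Existence in Theorem \ref{tm:main}}

Let $h_j\in\cH$ converge to $d$, and let $c_j\to c$. By Lemma \ref{lm:bounds}, a subsequence of $\sigma_j=\sigma(h_j,c_j)$ converges to some $\sigma$ with $\pi(\sigma)=c$. We show that $E(\sigma)$ contains a convex surface with induced metric $d$.

Change the $h_j$ by isotopies so that the hyperbolic metrics conformal to the $I_j^*$ converge smoothly. The exterior $N_j$ of the $j$-th surface is $\Sigma\times(0,\infty)$ with the metric $dt^2+h_j^t$, and by (\ref{eq:equi}),
$$ \sinh^2(t)\,I_j^*\leq h_j^t\leq\cosh^2(t)\,I_j^* . $$
By Lemma \ref{lm:bounds}, these metrics are locally uniformly bi-Lipschitz to a fixed one. The developing map of $N_j$ sends the ball of radius $t$ around a point of height $t$ isometrically onto a ball of $H^3$. After normalization, a subsequence of the developing maps therefore converges to an equivariant local homeomorphism. It defines a hyperbolic structure $N$ on $\Sigma\times(0,\infty)$.

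On $N_j$ the function $t$ has unit gradient, and $0\leq\hess t\leq\coth(t)\,g_E$. Read in the balls above, these functions converge in $C^1$. So $t$ is a height function on $N$. The endpoints of the vertical rays converge, so the projective structure of $N$ is $\sigma$. By (E3), $N$ is the exterior of a convex surface in $E(\sigma)$. Let $d'$ be its induced metric.

For fixed $t$ the level sets converge in $C^1$. So $h_j^{t_j}\to d'$ if $t_j\to0$ slowly enough. By (\ref{eq:equi}) and the bound on $\int H$,
$$ h_j^{t_j}\geq h_j,\qquad \area(h_j^{t_j})\leq\area(h_j)+Ct_j . $$
In the limit we obtain a $1$-Lipschitz surjection $(\Sigma,d')\to(\Sigma,d)$, homotopic to the identity. Area is continuous under convergence with a lower curvature bound \cite{BGP}, so $d$ and $d'$ have the same area. A $1$-Lipschitz surjection between compact Aleksandrov spaces without boundary, of the same dimension and volume, is an isometry \cite{Li}. Hence $d'=d$. \qed

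\paragraph{Proof of Theorem \ref{tm:min}}

The last argument, combined with uniqueness, shows that $\sigma(h_j,c_j)\to\sigma(d,c)$ whenever $h_j\to d$ and $c_j\to c$. By a diagonal argument, $\sigma(d,\cdot)$ is continuous. By existence, (\ref{eq:dW}) holds at every point of $\cT$. So $W_d$ is $C^1$, with differential $\sigma(d,\cdot)$.

Let $S_-<S_+$ be convex surfaces in $E(\sigma)$. Lemma \ref{lm:approx} provides smooth convex surfaces $S_1,S_2$ with $S_-<S_1<S_2<S_+$. Call $h_1,h_2$ their induced metrics, and write
$$ W_{d_+}-W_{d_-}=(W_{d_+}-W_{h_2})+(W_{h_2}-W_{h_1})+(W_{h_1}-W_{d_-}). $$
By Corollary \ref{cr:min} and Lemmas \ref{lm:approx} and \ref{lm:continuity}, each of the three terms attains its minimum at $\pi(\sigma)$. The middle one attains it nowhere else. \qed

\paragraph{Proof of Theorem \ref{tm:two}}

Suppose that $E(\sigma)$ contains such a pair of surfaces. By Theorem \ref{tm:min}, $c=\pi(\sigma)$ is the unique minimum point of $W_{d_+}-W_{d_-}$, so it depends only on $d_-$ and $d_+$. By Theorem \ref{tm:main}, $\sigma=\sigma(d_-,c)$. \qed

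\paragraph{Some open questions}

Can one end contain two different convex surfaces with the same marked induced metric? Theorem \ref{tm:smooth} excludes this when both are smooth convex. A negative answer in general would extend the rigidity theorem of \cite{Pr} from Fuchsian ends to all ends.

We do not know which pairs $(d_-,d_+)$ occur in Theorem \ref{tm:two}. Theorem \ref{tm:min} gives a necessary condition, and singles out the only possible end.

It would also be natural to look for a version of Theorem \ref{tm:main} in which the dual metric of a non-smooth surface is prescribed.

\end{document}
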